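\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\varepsilon_1}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\ls}{\lesssim}
\newcommand{\Rea}{\operatorname{Re}}

\title[Long-time existence of vortex sheets]{Long-time existence and sharp growth of supersonic vortex sheets for inviscid liquid-gas two-phase flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study how long a planar supersonic vortex sheet survives a small perturbation, for the two-dimensional liquid-gas model and, as a special case, the compressible Euler equations. A Sobolev perturbation of size $\e$ that is irrotational and has constant composition on each side of the front exists for a time $c\e^{-2/3}$. Its Sobolev norm is $O(\e t)$ and its Lipschitz norm is $O(\e t^{1/2})$ for $t\ge1$. Both rates are attained, and the estimates cannot be continued up to a large multiple of $\e^{-2/3}$. The proof uses three null coordinates attached to the roots of the Lopatinskii determinant, and a fixed point argument in place of the Nash--Moser iteration.
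\end{abstract}
\maketitle

\section{Introduction}

When a liquid and a gas move with a common velocity $\mathbf u$ and the inertia of the gas is neglected, their masses $n$ and $m$ satisfy
\begin{equation}\label{model}
\left\{\begin{aligned}
&\p_tm+\nabla\cdot(m\mathbf u)=0,\qquad \p_tn+\nabla\cdot(n\mathbf u)=0,\\
&\p_t(n\mathbf u)+\nabla\cdot(n\mathbf u\otimes\mathbf u)+\nabla p=0,\qquad p=(\gamma-1)(m+n)^\gamma,
\end{aligned}\right.
\end{equation}
where $\gamma>1$ and $(x,y)\in\R^2$. Where $m/n$ is constant, this is the isentropic Euler system. A planar vortex sheet is the steady solution equal to $(\bar m^\pm,\bar n^\pm,(\bar v^\pm,0))$ for $\pm y>0$, with positive masses and the same pressure $\bar p$ on both sides. The sound speeds are $c_\pm=(\gamma\bar p/\bar n^\pm)^{1/2}$. We assume throughout that
\begin{equation}\label{super}
\bar v^+-\bar v^->\big(c_+^{2/3}+c_-^{2/3}\big)^{3/2},\qquad \bar v^+-\bar v^-\ne\sqrt2\,(c_++c_-).
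\end{equation}
For $c_+=c_-$ this is the condition of Miles \cite{Miles} that the Mach number exceed $\sqrt2$.

Such sheets are stable for short times. Coulombel and Secchi \cite{CS04,CS08} proved a linear estimate with a loss of one derivative, and then local existence, for the isentropic Euler equations. The nonisentropic case is treated in \cite{MTW}. For \eqref{model}, the linear estimate is due to Ruan, Wang, Weng and Zhu \cite{RWWZ} and local existence to Huang, Wang and Yuan \cite{HWY}. Jia and Luo \cite{JL} recently combined such sheets with rarefaction waves. These existence theorems are local in time, and they do not say how long a perturbation of a given size lives.

On the other hand, Artola and Majda \cite{AM} predicted that the same sheets are unstable over long times. In their formal expansion, sound arriving at one of three resonant angles is strongly amplified, and the emitted waves then steepen; see \cite{LX} for the nonisentropic version. Amplified waves of this kind were justified for semilinear problems in \cite{CGW}, and approximate solutions of quasilinear problems were built in \cite{CW}. Williams \cite{W} explains why the known energy methods give no uniform estimate in the quasilinear regime. He also shows, on linear models, that amplification can be repeated.

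In this paper, we determine the time scale that separates these two behaviors. For potential flow on each side of the front, every compatible Sobolev perturbation of size $\e$ exists up to the time $c\e^{-2/3}$ and is amplified only once (Theorem \ref{main}). Suitable perturbations grow to size $\e^{1/3}$ by then, and their steepening makes the estimates fail before a time $C\e^{-2/3}$ (Theorem \ref{sharp}). To our knowledge, this is the first existence theorem for general Sobolev perturbations of an inviscid supersonic vortex sheet that reaches the time at which nonlinear effects are of leading order.

The difficulty is the following. On a time interval of length $T$, the sheet multiplies a resonant incoming wave by $T$. The outgoing waves then have gradient $\e T^{1/2}$. If they scattered back into a resonant direction at the rate allowed by the usual product estimates, the gain in one cycle would be $\e T^{5/2}$. To reach $T\sim\e^{-2/3}$ we must save a full factor $T$, and do so without losing derivatives.

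We take the three resonant outgoing phases as coordinates on space-time. The wave operator then contains only mixed derivatives, and a normal form shows that the mixed derivatives of the potential are not amplified. A quadratic term involves at most two of the three waves. Its derivative along the third coordinate is therefore small, and this derivative is elliptic on incoming waves. This saves the factor $T$. The lost derivative is recovered by showing that the resonant incoming waves are one derivative smoother than the solution.

Several tools are borrowed. Normal forms for wave equations go back to Shatah \cite{Sh}. We use Bony's paralinearization \cite{Bony}, H\"ormander's positive commutator method \cite{H71} and Taylor's decoupling at a boundary \cite{Tay}. The reduction to the boundary is in the spirit of \cite{AlM}, and of \cite{MST} for the linear sheet. Replacing the Nash--Moser scheme by paralinearization and a fixed point theorem is an idea of H\"ormander \cite{H90}.

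The paper is arranged as follows. Section \ref{S2} formulates the problem and states the results. In Section \ref{S3} we estimate the flow on one side of a prescribed front, and in Section \ref{S4} we improve the estimates at the resonant frequencies. Theorems \ref{main} and \ref{sharp} are proved in Sections \ref{S5} and \ref{S6}. Appendix \ref{SA} contains the proofs of two linear lemmas.

\section{Vortex Sheet Problem}\label{S2}

Write $\p=(\p_t,\p_x,\p_y)$ and $\p'=(\p_t,\p_x)$. The front is $\Gamma=\{y=\psi(t,x)\}$ and its two sides are $\Omega^\pm=\{\pm(y-\psi)>0\}$. On each side we set
\[
\mathbf u=(\bar v,0)+\nabla\phi,\quad b=\phi_t+\bar v\phi_x+\tfrac12|\nabla\phi|^2,\quad (m,n)=(\bar m,\bar n)\big(1-(\gamma-1)b/c^2\big)^{\frac1{\gamma-1}}.
\]
The momentum equation then holds by Bernoulli's law. The two mass equations reduce to
\begin{equation}\label{wave}
\mathbb L(\phi):=g^{ij}(\p\phi)\p_i\p_j\phi=\Box\phi+\p_iF^i(\p\phi)=0,\qquad \Box=\p_x^2+\p_y^2-c^{-2}(\p_t+\bar v\p_x)^2.
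\end{equation}
Here the $F^i$ are smooth and vanish to second order at $0$, and we sum over any system of linear coordinates on $\R^3$. The Rankine--Hugoniot conditions of a vortex sheet become
\begin{equation}\label{RH}
\mathbb B:=\begin{pmatrix}\psi_t+(\bar v^++\phi^+_x)\psi_x-\phi^+_y\\ \psi_t+(\bar v^-+\phi^-_x)\psi_x-\phi^-_y\\ b^+/c_+^2-b^-/c_-^2\end{pmatrix}=0\quad\text{on }\Gamma.
\end{equation}
The initial data $(\phi^\pm,\p_t\phi^\pm,\psi)|_{t=0}=(\phi_0^\pm,\phi_1^\pm,\psi_0)$ have \emph{size}
\[
\e=\sum_\pm\big(\|\phi_0^\pm\|_{H^{s+5}}+\|\phi_1^\pm\|_{H^{s+4}}\big)+\|\psi_0\|_{H^{s+5}}.
\]
For small $\e$ and $l\le s+4$, equation \eqref{wave} determines $\p_t^l\phi^\pm|_{t=0}\in H^{s+5-l}$, and the first line of \eqref{RH} determines $\p_t^l\psi|_{t=0}\in H^{s+9/2-l}$. The data are \emph{compatible} if, with these values, $\p_t^l\mathbb B|_{t=0}=0$ for $l\le s$.

We next describe the resonances. Let $(\tau,\ii k)$ be the symbol of $\p'$, with $\Rea\tau\ge0$ and $k\in\R$. Put $\tau_\pm=\tau+\ii\bar v^\pm k$ and $\mu_\pm=(\tau_\pm^2/c_\pm^2+k^2)^{1/2}$. We take $\Rea\mu_\pm>0$ for $\Rea\tau>0$ and extend by continuity. Let $\theta^\pm=\phi^\pm|_\Gamma$ and $h=(\theta^+,\theta^-,\psi)$. Outgoing linear waves satisfy $\phi_y^\pm=\mp\mu_\pm\theta^\pm$, and for them the linear part of $\mathbb B$ is $\M h$, where
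\[
\M=\begin{pmatrix}\mu_+&0&\tau_+\\0&-\mu_-&\tau_-\\ \tau_+/c_+^2&-\tau_-/c_-^2&0\end{pmatrix},\qquad \det\M=(\mu_++\mu_-)(\mu_+\mu_--k^2).
\]
We use the same letter for a symbol and its Fourier multiplier. A bounded symbol that is holomorphic in $\Rea\tau>0$ is \emph{causal}: for every $t^*$ it acts boundedly on $L^2(\{t<t^*\})$. The roots of $\det\M$ are well known \cite{Miles,RWWZ}. We need the following form of that result.

\begin{lemma}\label{lop}
There are three distinct speeds $\lambda_j\in(\bar v^-+c_-,\bar v^+-c_+)$ and a basis $\mathbf r_1,\mathbf r_2,\mathbf r_3$ of $\R^3$ such that
\[
\M\,(\mathbf r_1,\mathbf r_2,\mathbf r_3)=E(\tau,k)\operatorname{diag}(\tau+\ii\lambda_jk).
\]
The matrices $E^{\pm1}$ are homogeneous of degree $0$, continuous for $(\tau,k)\ne0$, and causal. For $\tau=-\ii\lambda k$ with $\lambda$ real and near $\lambda_j$, $E$ is a smooth real function of $\lambda$.
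\end{lemma}
\begin{proof}
There is no root with $k=0$. Put $\tau=-\ii\lambda k$ and $M_\pm=\pm(\bar v^\pm-\lambda)/c_\pm$. If $\lambda$ is real and $|M_\pm|\ge1$, then $\mu_\pm=\ii k\operatorname{sgn}(\bar v^\pm-\lambda)(M_\pm^2-1)^{1/2}$. Since $\bar v^+-\bar v^->c_++c_-$, the factor $\mu_++\mu_-$ has exactly one root. It is simple and is given by $M_+=M_->1$.

A root of the other factor solves the quartic equation $M_+^{-2}+M_-^{-2}=1$. The minimum of its left side on $(\bar v^-,\bar v^+)$ is $(c_+^{2/3}+c_-^{2/3})^3/(\bar v^+-\bar v^-)^2<1$. So the quartic has four simple real roots, and $\mu_+\mu_-=k^2$ exactly at the two that lie in $(\bar v^-,\bar v^+)$. The second condition in \eqref{super} makes the three roots distinct.

At a root, the kernel is spanned by $\mathbf r=(-c_+\mathfrak f(M_+),c_-\mathfrak f(M_-),1)$, where $\mathfrak f(M)=M(M^2-1)^{-1/2}$ is a strictly convex involution of $(1,\infty)$. The three points $(P_+,P_-)=(\mathfrak f(M_+),\mathfrak f(M_-))$ satisfy $c_+\mathfrak f(P_+)+c_-\mathfrak f(P_-)=\bar v^+-\bar v^-$. A strictly convex function cannot take one value at three collinear points, so the $\mathbf r_j$ form a basis. The columns $\M\mathbf r_j/(\tau+\ii\lambda_jk)$ of $E$ have removable singularities, and $\det E\ne0$ because the roots are simple.
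\end{proof}

Write $\mu_\pm=\ii\beta_j^\pm k$ at the $j$th root. The resonant outgoing phases are
\[
\xi_j^\pm=x-\lambda_jt\mp\beta_j^\pm y,\qquad j=1,2,3.
\]
On each side their differentials are three distinct null directions of $\Box$, so they are linearly independent. \emph{From now on $\p_j=\p/\p\xi_j$.} Let $\|u(t)\|_r=\sum_{|\alpha|\le r}\|\p^\alpha u(t)\|_{L^2}$, where $\p^\alpha$ includes time derivatives, and let $\langle t\rangle=(1+t^2)^{1/2}$. Our results are as follows.

\begin{theorem}\label{main}
There is an absolute constant $s_0$ with the following property. Assume \eqref{super} and let $s\ge s_0$ be an integer. There are $\e_0,c_0,C_0>0$ such that, for all compatible data of size $\e\le\e_0$, problem \eqref{wave}--\eqref{RH} has a unique solution $(\phi^\pm,\psi)\in H^{s+1}$ on
\[
0\le t\le c_0\,\e^{-2/3}.
\]
On this interval it satisfies
\begin{equation}\label{bounds}
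\frac{\|\p\phi^\pm(t)\|_s}{\langle t\rangle}+\frac{\|\p\phi^\pm(t)\|_{W^{s-2,\infty}}+\|\psi(t)\|_{H^{s-1}}}{\langle t\rangle^{1/2}}+\sum_{i\ne j}\|\p_i\p_j\phi^\pm(t)\|_{s-2}\le C_0\,\e.
\end{equation}
\end{theorem}

\begin{theorem}\label{sharp}
Under the same assumptions there are $\mathfrak a_0,c_1,T_0,C_*>0$ with the following property. For $0<\mathfrak a\le\mathfrak a_0$ and $T\ge T_0$ there are smooth compactly supported data, with $\psi_0=0$ and vanishing near the front, whose size satisfies $\e\simeq\mathfrak aT^{-3/2}$ and $T\le c_0\e^{-2/3}$, and for which:
\begin{enumerate}
\item[(i)] At some time $t\in[T/2,T]$,
\[
\|\p\phi^+(t)\|_{L^2}\ge c_1\e T,\qquad \|\p^2\phi^+(t)\|_{L^\infty}\ge c_1\e T^{1/2}.
\]
\item[(ii)] Let $\mathfrak a=\mathfrak a_0$, so that $T\simeq\e^{-2/3}$, and let $C_1>0$ be arbitrary. For all large $T$, there is no solution on $[0,C_*T]$ that satisfies \eqref{bounds} with $C_1$ in place of $C_0$.
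\end{enumerate}
\end{theorem}

\begin{remark}
The last term in \eqref{bounds} says that the amplified part of the flow consists of three slowly modulated plane waves on each side. For the data in (ii), the $L^2$ norm grows from at most $\e$ to $\e^{1/3}$ while the solution remains classical.
\end{remark}

\begin{remark}
Both theorems apply to the polytropic Euler equations, with or without a jump of entropy across the sheet. We do not treat vorticity or variable composition away from the front. Part (ii) shows that the time scale of Theorem \ref{main} is optimal for \eqref{bounds}. Its proof shows that the emitted wave steepens according to the Burgers equation, but it does not prove that a shock actually forms.
\end{remark}

\section{Long-Time Estimates on One Side of the Front}\label{S3}

In this section and the next we work in $\Omega=\Omega^+$ and drop the index $+$. The lower side reduces to this one under $(y,\psi)\mapsto(-y,-\psi)$. Constants in $\ls$ and $O(\cdot)$ depend only on $s$ and the planar sheet.

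\subsection{Null coordinates and norms}
Put $a_j=\p_j\phi$. Since the $d\xi_j$ are independent null covectors,
\[
\Box=2\sum_{i<j}\bar g^{ij}\p_i\p_j,\qquad \bar g^{ij}\ne0,\qquad \p_x=\p_1+\p_2+\p_3.
\]
We call $\p_1^{\alpha_1}\p_2^{\alpha_2}\p_3^{\alpha_3}$ \emph{mixed} if at least two of the $\alpha_i$ are nonzero. The fields
\[
X_j=\p_t+\lambda_j\p_x,\qquad Y_j=\p_y+\beta_j\p_x
\]
annihilate $\xi_j$, so they are combinations of the $\p_i$ with $i\ne j$.

Define $\zeta^{\rm in}$ and $\zeta^{\rm out}$ by $(\tau,\ii k,\mu)=\sum\zeta_j^{\rm in}d\xi_j$ and $(\tau,\ii k,-\mu)=\sum\zeta_j^{\rm out}d\xi_j$. For all $j,l$ and $\Rea\tau\ge0$,
\begin{equation}\label{zeta}
|\zeta_j^{\rm in}|\simeq|\tau|+|k|,\qquad |\zeta_j^{\rm out}-\ii k\,\delta_{jl}|\ls|\tau+\ii\lambda_lk|.
\end{equation}
Indeed, $\sum_{i<j}\bar g^{ij}\zeta_i^{\rm in}\zeta_j^{\rm in}=0$, so if one component vanished, two would. Then $(\tau,\ii k,\mu)=\ii k(-\lambda_l,1,-\beta_l)$ for some $l$, whereas $\mu=\ii\beta_lk\neq0$ there. The second estimate holds because $\mu$ is smooth near the roots.

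Let $T\ge10$ and $\ee\ge\e$, and suppose that
\[
\kappa:=\ee T^{3/2}
\]
is small. We prescribe $h=\sum h_j\mathbf r_j\in H^\infty(\R^2)$, vanishing for $t<-1$, and a source $f\in H^\infty(\R^3)$, supported in $|t|\le1$, with
\begin{equation}\label{hyp}
\|h\|_{H^{s+1}}\le\ee T,\qquad \sum_j\|X_jh_j\|_{H^{s-1}}\le\ee,\qquad \|f\|_{H^{s+3}}\ls\e.
\end{equation}
Integration along $X_j$ gives
\begin{equation}\label{hsup}
\sup_{t\le T}\|h(t)\|_{s-1}\ls\ee T^{1/2}=\kappa/T.
\end{equation}
We study the Dirichlet problem
\begin{equation}\label{dir}
\mathbb L(\phi)=f\ \text{ in }\Omega,\qquad \phi|_\Gamma=\theta,\qquad \phi=0\ \text{ for }t<-1,
\end{equation}
and put
\[
N=\phi_y|_\Gamma,\qquad z=N+\mu\theta.
\]
The function $z$ measures the wave that arrives at the front.

Fix $\eta_0\in C_c^\infty(-\frac14,\frac14)$ equal to $1$ near $0$, and let $u^\flat(t,x,y)=u(t,x,y+\eta_0(y)\psi)$ for $y>0$. Derivatives of $\phi$ are taken before this change of variables. On a time interval $t<t^*\le T$, let $[u]_r=\sup_t\|u(t)\|_r$, and let $|\cdot|_r$ be the $H^r$ norm in $(t,x)$. For a function on $\Omega$ we put $|u|_r=\sum_{|\alpha|\le r}|(\p^\alpha u)|_\Gamma|_0$. We write $L^1L^2$ for $L^1_tL^2_{x,y}$.

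\subsection{Linear estimates}
In the next two lemmas, $u$ is defined for $y>0$ and $t<t^*\le T$, and vanishes for $t<-1$. They are proved in Appendix \ref{SA}.

\begin{lemma}\label{linA}
Let $L=\Box+\tilde g^{ij}\p_i\p_j+\tilde b^i\p_i$ with $\|\tilde g\|_{W^{1,\infty}}+\|\tilde b\|_{L^\infty}\le\kappa'/T$. For each $\delta>0$, if $\kappa'$ is small enough, then
\begin{align}
[\p u]_0+|\p u|_0&\ls|\p'u|_0+\|Lu\|_{L^1L^2},\label{A1}\\
|(\p_y+\mu)u|_0&\ls\delta|\p'u|_0+\|Lu\|_{L^1L^2},\label{A2}
\end{align}
with constants independent of $\delta$.
\end{lemma}

\begin{lemma}\label{linB}
Let $I[F]=\int_0^\infty e^{-\mu y}F(\cdot,y)\,dy$, so that $(\p_y+\mu)u|_{y=0}=-I[\Box u]$. Let $F_{\rm loc}$ denote a function supported in $y\le1$. Then, for all $i$ and $l$,
\begin{equation}\label{B1}
|I[F]|_0\ls\|F\|_{L^1L^2},\quad |I[F_{\rm loc}]|_0\ls\|F_{\rm loc}\|_{L^2},\quad |I[\p_iH]|_0\ls|H|_0+\|\p_lH\|_{L^1L^2}.
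\end{equation}
If $\Box u=F_{\rm loc}+\p_iH^i$, then
\begin{equation}\label{B2}
[u]_0\ls|u|_0+\|F_{\rm loc}\|_{L^2}+\|H\|_{L^1L^2}.
\end{equation}
\end{lemma}

\subsection{The nonlinear Dirichlet problem}

\begin{proposition}\label{one}
Let $\delta>0$ be small, and let $\kappa$ be small depending on $\delta$. Then \eqref{dir} has a unique smooth solution for $t<T$, and
\begin{gather}
[\p\phi]_s+|\p\phi|_s\ls\ee T,\qquad \sum_{i\ne j}[\p_i\p_j\phi]_{s-2}\ls\ee,\label{Pa}\\
\sup_{t,y}\|(\p^\alpha\phi)^\flat(t,\cdot,y)\|_{L^2_x}\ls\kappa/T\quad(1\le|\alpha|\le s),\label{Pb}\\
|z|_{s-1}+T^{-1}|z|_s\ls\delta\ee+\e,\qquad |z+I[f^\flat]|_0\ls\kappa\ee.\label{Pc}
\end{gather}
\end{proposition}

\begin{proof}
By the classical local theory of the Dirichlet problem (see \cite{DH,BS}), a smooth solution exists as long as $\p\phi$ is small in $L^\infty$ and bounded in $H^s$. Assume that \eqref{Pa} holds for $t<t^*$ with a constant $K$. It suffices to recover it with a constant independent of $K$ when $\kappa$ is small. We write $O_K$ when constants may depend on $K$. A term containing $f$ is supported in $|t|\le1$ and is $O(\e)$ in all the norms below.

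\emph{Step 1. Pointwise bounds.} For a mixed derivative $w$ of order at most $s$, the trace inequality gives $\|w^\flat\|_{L^2_x}^2\ls[w]_0[\p_yw]_0=O_K(\ee^2T)$.

Now let $w=(\p_j^r\phi)^\flat$ with $1\le r\le s-1$. By \eqref{hsup}, $Y_jw$ is a sum of mixed derivatives and of $O(\kappa/T)(\p^{r+1}\phi)^\flat$. Hence $[Y_jw]_0=O_K(\ee)$. We use the identities
\[
\|w(y)\|^2_{L^2_x}=-2\int_y^\infty\!\!\int w\,Y_jw,\qquad \|\p_xw(y)\|^2_{L^2_x}=2\int_y^\infty\!\!\int\p_x^2w\,Y_jw.
\]
Both right sides are $O_K(\ee^2T)$. Since $\p_j^s-\p_x\p_j^{s-1}$ is a sum of mixed derivatives, this proves \eqref{Pb} with $O_K$. In particular $\|\p\phi\|_{W^{s-2,\infty}}=O_K(\kappa/T)$. So Lemma \ref{linA} applies to $L=g^{ij}(\p\phi)\p_i\p_j$, written in the straightened variables.

\emph{Step 2. Products.} A \emph{product} is a term $c\,w_1\cdots w_l$ with $l\ge2$. Here $c$ is a smooth function of the first derivatives, and $w_i$ is a derivative of $\phi$ of order $r_i\in[1,s+1]$, with $\sum(r_i-1)\le s+1$. On $\Gamma$ we also allow derivatives of $\psi$. All factors but the highest are $O_K(\kappa/T)$ in $L^\infty$, so every product $\Pi$ satisfies
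\begin{equation}\label{prod}
[\Pi]_0+|\Pi|_0=O_K(\kappa\ee).
\end{equation}
A product in $\Omega$ is \emph{good} if all $r_i\le s$, $\sum(r_i-1)\le s$, and either $l\ge3$ or some factor is mixed. A good product satisfies
\begin{equation}\label{good}
[\Pi]_0=O_K(\kappa\ee/T),\qquad\text{hence}\qquad \|\Pi\|_{L^1L^2}=O_K(\kappa\ee).
\end{equation}
This is clear for $l\ge3$. Let $l=2$ and let $w_1$ be mixed. If $r_2\le s-1$, put $w_2$ in $L^\infty$. If $r_2=s$, then $r_1=2$; put $w_1$ in $L^2_yL^\infty_x$ and use \eqref{Pb} for $w_2$.

\emph{Step 3. Boundary identities and the top order.} Let $P(\p)$ be homogeneous of order $r\le s$, with constant coefficients. Divide it as $P=P_0(\p')+P_1(\p')\p_y+P_2(\p)\Box$. By the equation, the chain rule and $N=z-\mu\theta$,
\begin{align}
P(\p)\phi|_\Gamma&=P(\zeta^{\rm out})\theta+P_1(\p')z+O(\e)+O_K(\kappa\ee)\quad\text{in }H^1,\label{tr1}\\
(\p_y+\mu)P(\p)\phi|_\Gamma&=P(\zeta^{\rm in})z+O(\e)+O_K(\kappa\ee)\quad\text{in }L^2.\label{tr2}
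\end{align}
For the second identity, note that $\p_yP=P_0\p_y+P_1\mu^2$ modulo $\Box$, and $P(\zeta^{\rm in})=P_0+\mu P_1$.

Take $u=\p'^\alpha\phi$ with $|\alpha|\le s$. Then $Lu-\p'^\alpha f$ is a sum of products, so $\|Lu\|_{L^1L^2}=O(\e)+O_K(\kappa\ee T)$. Apply Lemma \ref{linA} with \eqref{tr1} and \eqref{tr2}, and recover the remaining $y$ derivatives from the equation. This gives
\begin{equation}\label{top}
[\p\phi]_s+|\p\phi|_s\ls\ee T+O_K(\kappa\ee T),\qquad |z|_s\ls\delta\ee T+\e+O_K(\kappa\ee T).
\end{equation}

\emph{Step 4. The normal form.} Let $q_{ij}=(\p g^{jj}/\p a_i)(0)$. The equation reads
\[
\Box\phi+\sum_{i,j}q_{ij}a_i\p_ja_j=f+\text{good products}.
\]
For $i\ne j$, with no summation, put
\[
G_{ij}=2\bar g^{ij}\p_i\p_j\phi+\Pi_{ij},\qquad \Pi_{ij}=q_{ij}a_i\p_ja_j+q_{ji}a_j\p_ia_i.
\]
We claim that, up to terms containing $f$,
\begin{align}
L\p^\alpha G_{ij}&=\text{a sum of good products}\qquad(|\alpha|\le s-3),\label{G1}\\
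\Box G_{ij}&=\text{a sum of first derivatives of good products}.\label{G2}
\end{align}
By the differentiated equation, $LG_{ij}$ is a sum of products with $r_i\le3$ and $\sum(r_i-1)=3$. In $L\p_i\p_j\phi$, the quadratic terms without a mixed factor are
\[
-q_{ij}\,\p_ia_i\,\p_j^2a_j-q_{ji}\,\p_ja_j\,\p_i^2a_i.
\]
In $L\Pi_{ij}$ they are $-2\bar g^{ij}$ times the same expression. So they cancel in $LG_{ij}$, and differentiation gives \eqref{G1}.

For \eqref{G2}, let $l$ be the third index. Then
\[
\Box G_{ij}=2\bar g^{ij}\p_i\p_j(\Box\phi+\Pi_{ij})+2(\bar g^{il}\p_i+\bar g^{jl}\p_j)\p_l\Pi_{ij}.
\]
The term $\p_l\Pi_{ij}$ is a sum of good products. Each monomial $a_{i'}\p_{j'}a_{j'}$ left in $\Box\phi+\Pi_{ij}$ lacks the index $i$ or the index $j$. Its derivative in the missing index is a sum of good products. This proves \eqref{G2}.

\emph{Step 5. The incoming wave and the mixed derivatives.} We have
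\[
\Box\phi^\flat=f^\flat-\p_i\big(F^i(\p\phi)^\flat\big)+F_{\rm loc}.
\]
Here $F_{\rm loc}$ comes from the change of variables, and $\|F_{\rm loc}\|_{L^2}=O_K(\kappa\ee)$ by \eqref{hsup} and Step 1. The part of $F^i$ that vanishes to third order contributes good products. For each monomial $H=(a_{j}a_{j'})^\flat$ of the quadratic part, use the last estimate in \eqref{B1} with $l\notin\{j,j'\}$. By \eqref{prod} and \eqref{good},
\begin{equation}\label{zlow}
|z+I[f^\flat]|_0=O_K(\kappa\ee).
\end{equation}

Write $G=(G_{ij})$. Apply \eqref{A2} to $\p_1^{s-3}G_{12}$ and use \eqref{G1} and \eqref{tr2}. By \eqref{zeta}, any monomial of degree $s-1$ in $(\tau,k)$, divided by $(\zeta_1^{\rm in})^{s-2}\zeta_2^{\rm in}$, is a bounded causal symbol. Together with \eqref{zlow}, this gives
\[
|z|_{s-1}\ls\delta|G|_{s-2}+\e+O_K(\kappa\ee).
\]
If $P$ is mixed of order $r$, then $|P(\zeta^{\rm out})|\ls(|\tau|+|k|)^{r-1}|\tau+\ii\lambda_lk|$ for every $l$, again by \eqref{zeta}. So \eqref{tr1} and \eqref{hyp} give
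\[
|G|_{s-2}\ls\ee+|z|_{s-1}+O_K(\kappa\ee).
\]
For small $\delta$ and $\kappa$ we conclude that $|G|_{s-2}\ls\ee$ and $|z|_{s-1}\ls\delta\ee+\e$.

Now \eqref{A1} and \eqref{G1} give $[\p G]_{s-3}\ls\ee$. Likewise \eqref{B2} and \eqref{G2} give $[G]_0\ls\ee$; the change of variables again adds a term $F_{\rm loc}=O_K(\kappa\ee)$. By \eqref{prod}, $[\p_i\p_j\phi]_{s-2}\ls\ee$. This and \eqref{top} close the bootstrap and prove the proposition.
\end{proof}

\section{Estimates at the Resonant Frequencies}\label{S4}

We keep the hypotheses of Proposition \ref{one}, and show that the resonant incoming wave has one more derivative than the solution.

Frequencies are now real: $\tau=\ii\omega$, $\zeta'=(\omega,k)$, and $\zeta\in\R^3$ is dual to $(t,x,y)$. Let $\mathcal C$ be a small conic neighborhood of the three lines $\omega=-\lambda_jk$. On $\mathcal C$ the symbol $\mu$ is smooth, imaginary and nonzero. The letter $\chi$ denotes smooth real multipliers of order $0$ in $\zeta'$, supported in $\mathcal C\cap\{|\zeta'|\ge1\}$ and equal to $1$ near the three lines at high frequency. Let $\eta=\eta(t/T)$ equal $1$ for $t\le T/2$ and $0$ for $t\ge3T/4$. Norms are now taken over all $t\in\R$.

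We write $\Psi^r$ for operators with uniformly bounded symbols in $S^r_{1,0}$, and use the calculus of \cite[Section 18.1]{H3}. For operators whose symbols depend on the solution, we use only a fixed number of terms of the calculus, on Sobolev spaces of fixed order. This requires a fixed number of derivatives of the coefficients, and that number determines $s_0$. Errors between regions separated in time by a distance $\gtrsim T$ are $O(\ee T^{-10})$ and will be omitted. We use the weights
\[
\varrho_0^2=T^{-1}+\langle t\rangle^{-2},\qquad \varrho^2=\varrho_0^2+\langle y\rangle^{-2}.
\]
They satisfy $|\p^\alpha\varrho|\ls\varrho$ and $\varrho(\mathbf x)\ls\varrho(\mathbf x')\langle\mathbf x-\mathbf x'\rangle$ uniformly in $T$, and likewise for $\varrho_0$. Hence conjugation by them preserves $\Psi^r$.

\subsection{Traces on planes parallel to the front}

\begin{lemma}\label{planes}
For every cutoff $\chi$ as above,
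\begin{align*}
\sup_{y>0}|\chi\p(\eta(\p^\alpha\phi)^\flat)|_0&\ls\ee T\qquad(1\le|\alpha|\le s),\\
\sup_{y>0}|\chi\eta(\p^\alpha\phi)^\flat|_0&\ls\ee\qquad(\p^\alpha\text{ mixed},\ |\alpha|\le s).
\end{align*}
\end{lemma}
\begin{proof}
Normalize the straightened operator $L$ so that $\p_y^2$ has coefficient $1$. For a function $u$, multiply $L\chi u$ by $\p_y\chi u$ and integrate over $y>y_0$. The boundary term is $\frac12(|\p_y\chi u|_0^2+|\mu\chi u|_0^2)$, up to a relative error $O(\kappa/T)$. Since $\|[L,\chi]u\|_{L^2}\ls T^{-1}\|\p u\|_{L^2}$, we obtain
\[
\sup_y|\chi\p u|_0\ls\|\varrho_0^{-1}Lu\|_{L^2}+\|\varrho_0\p u\|_{L^2}.
\]
The choice $u=\eta(\p^\alpha\phi)^\flat$ gives the first bound, by \eqref{prod}. For $u=\eta(\p^\alpha G)^\flat$ with $|\alpha|\le s-3$, the right side is $O(\ee)$ by \eqref{G1} and \eqref{good}. The terms coming from $\Pi_{ij}$, from $\p_t\eta$ and from the change of variables are $O(\ee)$ on each plane by \eqref{Pb}. This gives the second bound.
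\end{proof}

\subsection{Propagation along the incoming rays}
The \emph{incoming lines} are $\R(-\lambda_j,1,\beta_j)\subset\R^3$. By \eqref{zeta}, all three of $\p_1,\p_2,\p_3$ are elliptic near them.

\begin{lemma}\label{inc}
There is a multiplier $A(D)$ of order $0$ on $\R^3$, equal to $1$ at high frequency in a conic neighborhood of the incoming lines, with the following property. Let $\varsigma(t/T,y)$ be a cutoff supported in $\{|t|<T/4,\ 1<y<2\}$, and let $1\le|\alpha|\le s+2$. Then $\|A\varsigma\p^\alpha\phi\|_{L^2}\ls\ee T$. If $\p^\alpha$ is mixed, then $\|A\varsigma\p^\alpha\phi\|_{L^2}\ls\ee$.
\end{lemma}

\begin{proof}
\emph{Step 1. Extension.} Extend $\eta a_j$ from $\{y>\frac12\}$ to a function $\tilde a_j$ on $\R^3$, by a reflection of high order along the lines of $Y_j$. This reflection preserves $t$ and $\xi_j$, and commutes with $\chi$. Hence, for $i\ne j$, $\p_i\tilde a_j$ is a combination of reflections of the $\p_l(\eta a_j)$ with $l\ne j$. By Proposition \ref{one} and Lemma \ref{planes},
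\begin{equation}\label{ext}
\begin{gathered}
\|\tilde a\|_{H^s}\ls\ee T^{3/2},\qquad \|\tilde a\|_{W^{s-2,\infty}}\ls\kappa/T,\qquad \|\varrho\tilde a\|_{H^{s-1}}\ls\ee T,\\
\|\p_i\tilde a_j\|_{H^{s-2}}\ls\ee T^{1/2},\qquad \|\varrho\chi\p_i\tilde a_j\|_{H^{s-2}}\ls\ee\qquad(i\ne j).
\end{gathered}
\end{equation}
Define the residuals
\[
e_0=\sum_{i\ne j}\bar g^{ij}\p_i\tilde a_j+\p_iF^i(\tilde a)-f,\qquad e_j=\p_1\tilde a_j-\p_j\tilde a_1.
\]
They vanish in $\{y>\frac12,\ t<T/2\}$, and $\|\varrho\chi e\|_{H^{s-2}}\ls\ee$ by \eqref{ext}.

\emph{Step 2. A scalar equation.} Take high-frequency conic cutoffs $A_1,A_2$ around the incoming lines. We require that $A_2=1$ near the support of $A_1$, and that $\chi=1$ and all $\p_j$ are elliptic on the support of $A_2$. Let $\mathcal T$ be a paraproduct with aperture so small that $A_1\mathcal T_b=A_1\mathcal T_bA_2$. Write
\[
F^i(\tilde a)=\mathcal T_{F^i_j(\tilde a)}\tilde a_j+\mathcal R^i,\qquad F^i_j=\p F^i/\p a_j.
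\]
A quadratic monomial contributes the remainder $\mathcal R(\tilde a_j,\tilde a_{j'})$, where $\mathcal R(u,v)=uv-\mathcal T_uv-\mathcal T_vu$. This bilinear map obeys the Leibniz rule, and $\|\mathcal R(u,v)\|_{H^{s+1}}\ls\|u\|_{W^{3,\infty}}\|v\|_{H^{s-2}}$ \cite{Bony,Met}. Choose $l\notin\{j,j'\}$. Then
\[
\|A_1\mathcal R(\tilde a_j,\tilde a_{j'})\|_{H^{s+2}}\ls\|\p_l\mathcal R(\tilde a_j,\tilde a_{j'})\|_{H^{s+1}}\ls\frac\kappa T\,\ee T^{1/2}.
\]
For the part $F_3$ of $F^i$ that vanishes to third order, apply Bony's theorem to $\nu^{-3}F_3(\nu\,\cdot)$ with $\nu=\kappa/T$. Its remainder is $O(\nu^2\|\tilde a\|_{H^s})$ in $H^{s+2}$. Altogether,
\begin{equation}\label{rem}
T^{1/2}\|A_1\mathcal R^i\|_{H^{s+2}}\ls\kappa\ee.
\end{equation}

Put $\Phi=A_2\p_1^{-1}\tilde a_1$ and $w=\langle D\rangle^s\Phi$. Then $A_2\tilde a_j=\p_j\Phi+A_2\p_1^{-1}e_j$. Since $\Phi=A_2(\p_1\p_2)^{-1}\chi\p_2\tilde a_1$, we have $\|\varrho w\|_{L^2}\ls\ee$. Let
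\[
P=\langle D\rangle^s\big(\Box+\p_i\mathcal T_{F^i_j(\tilde a)}\p_j\big)\langle D\rangle^{-s}\in\Box+\frac\kappa T\Psi^2.
\]
Its principal symbol $p$ is real. The function $A_1Pw$ equals $A_1\langle D\rangle^s(f-\p_i\mathcal R^i)$ plus pseudodifferential operators applied to $\chi e$.

Let $Q=\Op(q)\in\Psi^0$, with $q$ supported in $\{y\ge\frac34,\ t\le T/3\}\times\{A_1=1\}$. This set is separated from the support of $e$. Also $\varrho^{-1}\le\min(T^{1/2},\langle t\rangle,\langle y\rangle)$. We use these three bounds for $\mathcal R^i$, $f$ and $e$ respectively. By \eqref{rem} and the rapid decay of kernels off the diagonal,
\begin{equation}\label{Pw}
\|\varrho^{-1}QPw\|_{H^1}\ls\ee.
\end{equation}

\emph{Step 3. A positive commutator.} Let $\bar p$ be the symbol of $\Box$, and let $\mathsf H=(\p_\omega\bar p)^{-1}\{p,\cdot\}$. For $p=\bar p$, on the $j$th incoming line, $\mathsf Hy=-v_j$, where
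\begin{equation}\label{vj}
v_j=\beta_jc^2/(\bar v-\lambda_j)>0.
\end{equation}
So, if the support of $A_2$ is narrow, on it we have
\[
\mathsf Ht=1+O(\kappa),\qquad -\mathsf Hy\gtrsim1,\qquad |\mathsf H\zeta|\ls\kappa|\zeta|/T.
\]
The function $\varpi=10-t/T-\arctan t+\arctan y$ is comparable to $1$ for $|t|\le T$, and $-\mathsf H\varpi\gtrsim\varrho^2$.

Let $d(\zeta)$ be the squared angle from $\zeta$ to the nearest incoming line. Fix $d_0>0$ so that $A_1=1$ at high frequency on $\{d\le9d_0\}$. Take
\[
q=q_1\big(d(\zeta)/d_0+t/T\big)\,q_2(t/T)\,q_3(y)\,q_4(|\zeta|),
\]
with smooth nonnegative factors as follows. The function $q_1$ decreases from $1$ to $0$ inside $(3,8)$. The function $q_2$ increases from $0$ to $1$ inside $(-1,-\frac12)$ and decreases to $0$ inside $(\frac14,\frac13)$. The function $q_3$ increases from $0$ to $1$ inside $(\frac34,1)$, and $q_4$ cuts off bounded frequencies.

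For small $\kappa$ we have $\mathsf Hq\le0$, except at bounded frequencies and for $t\le-T/2$. The first region is controlled by $\|\varrho w\|_{L^2}$. In the second, $w$ is negligible because $\tilde a=0$ for $t<-1$.

Let $\frac12\le r\le2$ and $\mathcal A=Q^*BQ$, where $B$ is self-adjoint with principal symbol $(\p_\omega\bar p)^{-1}|\zeta|^{2r}\varpi$ on the support of $q$. Every derivative in $(t,x,y)$ of these symbols is $O(\varrho^2)$ in its class. Hence $\ii(\mathcal AP-P^*\mathcal A)\in\varrho\,\Psi^{2r}\varrho$. Outside the two regions above, its principal symbol is at least
\[
(c\varrho^2-C\kappa/T)|\zeta|^{2r}q^2\gtrsim\varrho^2|\zeta|^{2r}q^2.
\]
The sharp G\aa rding inequality therefore gives
\[
\|\varrho Qw\|_{H^r}\ls\|\varrho^{-1}QPw\|_{H^{r-1}}+\|\varrho\tilde Qw\|_{H^{r-1/2}}+\ee,
\]
where $\tilde q$ has the same form as $q$ and equals $1$ on its support. We use this for $r=\frac12,1,\frac32,2$ with nested cutoffs. By \eqref{Pw}, $\|\varrho Qw\|_{H^2}\ls\ee$.

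\emph{Step 4. Conclusion.} Let $A$ be supported where $d\le2d_0$ and $q_4=1$. On the support of $\varsigma$ write $\p^\alpha\phi=\p^{\alpha'}\tilde a_j$. By Steps 1--3, $\|A\varsigma A_2\p^{\alpha'}\tilde a_j\|_{L^2}\ls\ee$. The operator $A\varsigma(1-A_2)$ is smoothing, and its kernel decays rapidly in $y$. Up to a negligible error we may insert $\chi$ on its right, because $\varsigma$ is slow in $t$ and independent of $x$. So the remaining term is $O(\|\varrho\tilde a\|_{L^2})$. In the mixed case it is $O(\|\varrho\chi\p_i\tilde a_j\|_{L^2})$ for some $i\neq j$. The lemma follows from \eqref{ext}.
\end{proof}

\subsection{The outgoing relation on the front}
In the principal part of the straightened operator $L$, replace $\p'$ by $\ii\zeta'$ and $\p_y$ by $\ell$. On $\mathcal C$ there are two distinct imaginary roots $\ell_\pm=\pm\mu+O(\kappa|\zeta'|/T)$, odd in $\zeta'$. On $y=0$ they are smooth functions of $(\p\phi|_\Gamma,\p'\psi,\zeta')$. In $\Op(\ell_-)$ a cutoff $\chi$ is understood.

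\begin{lemma}\label{layer}
Let $u=\eta\,((\p^\alpha\phi)^\flat)_{|\alpha|=s}$. Let $\eta_1(t/T)$ equal $1$ for $|t|\le T/8$ and vanish for $|t|\ge T/6$. For a sufficiently narrow cutoff $\chi_1$,
\[
\big|\eta_1\chi_1\big(\p_yu-\Op(\ell_-)u\big)|_{y=0}\big|_1\ls\ee.
\]
\end{lemma}

\begin{proof}
In this proof $\Psi^r$ denotes tangential operators, and $\|\cdot\|_{(r)}$ is the norm of $L^2_y((0,3);H^r)$. By Lemma \ref{planes} and \eqref{Pb},
\begin{equation}\label{loc}
\|\chi\p u\|_{(0)}+\|u\|_{(0)}+\|\p_yu\|_{(-1)}\ls\ee T.
\end{equation}
For the last term we used the equation: a derivative of $\phi$ of order $s+1$ is a sum of terms $\p'\p^s\phi$, $\p^{s-1}f$ and products.

Differentiate the equation $s$ times. Regard the products with a factor of order $s+1$ or $s$ as linear terms in $u$, with coefficients $O(\kappa/T)$. For $t<T/2$ we get
\[
(\p_y^2+P_1\p_y+P_2)u=F,\qquad \|F\|_{(1)}\ls\ee,
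\]
by \eqref{Pb}. Here $P_1$ and $P_2$ are tangential differential operators with scalar principal parts.

Put $\Lambda_-=\Op(\ell_-+\ell_0)$ and $\Lambda_+=-P_1-\Lambda_-$. The operator above differs from $(\p_y-\Lambda_+)(\p_y-\Lambda_-)$ by $P_2+P_1\Lambda_-+\Lambda_-^2+\p_y\Lambda_-$. Where $\chi=1$, the second-order symbol of this difference vanishes. Its first-order symbol is $(\ell_--\ell_+)\ell_0$ plus an element of $\frac\kappa TS^1$. We choose the matrix $\ell_0\in\frac\kappa TS^0$ to cancel it. The difference is then in $T^{-1}\Psi^0$ on that region.

Let $Q=\Op(q)$, where the scalar symbol $q$ equals $\eta_1\chi_1$ at $y=0$ and is constant along the bicharacteristics of $\p_y-\ell_+$. For $y\le3$ these curves move $(t,x)$ by $O(1)$ and the direction of $\zeta'$ by $O(\kappa/T)$. We may assume that $T$ is large. The derivatives of $q$ in $(t,x,y)$ are $O(1/T)$, and $[\p_y-\Lambda_+,Q]\in T^{-1}\Psi^{-1}$. By \eqref{loc}, the function $Z=Q(\p_y-\Lambda_-)u$ satisfies
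\begin{equation}\label{Zeq}
\|(\p_y-\Lambda_+)Z\|_{(1)}\ls\ee.
\end{equation}
Fix a nonzero $\varsigma\in C_c^\infty(1,2)$, regarded as a function of $y$. Since $\Lambda_+$ has an imaginary scalar principal symbol, the energy estimate in $y$ gives
\begin{equation}\label{Zen}
\mathcal Z:=\sup_{0\le y\le3}|Z|_1\ls\ee+\|\varsigma Z\|_{H^1(\R^3)}.
\end{equation}

On $\mathcal C$ we have $\p_y+\mu=Y_j+m_j(\zeta')X_j$ with $m_j$ smooth of order $0$. Let $u'$ collect the mixed components of $u$. For $1<y<2$ it follows that
\[
Z=S\chi\p u'+T^{-1}S'\chi u,\qquad S\in\Psi^0,\quad S'\in\Psi^1,
\]
with a wider cutoff $\chi$, and with $S$ and $S'$ supported in $|t|<T/5$. Let $A'$ be a cutoff like $A$, supported where $A=1$. Its compositions with $S$ and $S'$ are pseudodifferential operators on $\R^3$ \cite[Theorem 18.1.35]{H3}. So Lemmas \ref{planes} and \ref{inc} give
\begin{equation}\label{Zlow}
\|\varsigma Z\|_{H^{-1}}+\|\varsigma'Z\|_{H^{-1}}+\|A'\varsigma Z\|_{H^1}\ls\ee.
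\end{equation}
If $\chi_1$ is narrow, then $\p_y-\mu$ is elliptic wherever $\zeta'$ is near the support of $q$ and $A'\ne1$. By \eqref{Zeq} and \eqref{Zlow},
\[
\|\varsigma Z\|_{H^1}\ls\ee+\kappa\mathcal Z+\|\varsigma Z\|_{L^2}+\|\varsigma'Z\|_{L^2}\ls\ee+\kappa\mathcal Z+\ee^{1/2}(\mathcal Z+\ee)^{1/2}.
\]
The last step is interpolation between $H^{-1}$ and $H^1$. With \eqref{Zen}, we get $\mathcal Z\ls\ee$. Finally $|\Op(\ell_0)u|_1\ls\ee$ at $y=0$, by \eqref{Pa}.
\end{proof}

\section{Proof of the Main Result}\label{S5}

\subsection{The approximate solution}
Lift the time derivatives determined by the data to functions $\phi^{a\pm}\in H^{s+5}(\R^3)$ and $\psi^a\in H^{s+5}(\R^2)$, supported in $|t|<1$ and of size $O(\e)$. Let $h^a$ be the corresponding boundary values. On the two sides of $\{y=\psi^a\}$ and on this surface, set
\[
f^\pm=\mathbf 1_{t<0}\,\mathbb L(\phi^{a\pm}),\qquad f^0=\mathbf 1_{t<0}\,\mathbb B(\phi^a,\psi^a).
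\]
Extend $f^\pm$ to $\R^3$ by reflection in $y$. By construction and compatibility, $\|f^\pm\|_{H^{s+3}}+|f^0|_{s+1}\ls\e$.

Let $\ee=M_0\e$. We shall fix $M_0$ large and $\delta,\sigma$ small, and then require that $\kappa\le\delta$ be small and $\sigma T\ge1$. No implicit constant depends on these choices. Let
\[
\mathcal K=\Big\{h\in H^{s+1}(\R^2;\R^3):\ h=h^a\text{ for }t<0,\ \ |h|_{s+1}\le\ee T,\ \ \sum_j|X_jh_j|_{s-1}\le\ee\Big\}.
\]
This set is convex, weakly compact and contains $h^a$.

For $h\in\mathcal K$ we solve \eqref{dir} on both sides. To do so, mollify $h$ and $f^\pm$ with kernels supported in $t>0$, which preserves \eqref{hyp}, and pass to the limit. The limit is the unique classical solution of \eqref{dir}. All the estimates above and below are proved for the smooth approximations, and pass to the limit by weak lower semicontinuity. For $t<0$ we have $\phi^\pm=\phi^{a\pm}$.

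\subsection{The equation on the front}
Since $\p'\phi|_\Gamma=\p'\theta-N\p'\psi$, the expression $\mathbb B$ is a smooth function of $(\p'h,N^+,N^-)$. Put
\[
V=\eta\,(\p'h,N^+,N^-),\qquad \B[h]=\M h+\eta\,(\mathbb B-\M h)-f^0.
\]
Then $\B[h]=0$ for $t<0$, and $\B[h]=\mathbb B$ for $0<t<T/2$. We look for $h\in\mathcal K$ with $\B[h]=0$ for $t<\sigma T$. With $z^\pm=\pm N^\pm+\mu_\pm\theta^\pm$, we have
\begin{equation}\label{Bz}
\mathbb B=\M h+(-z^+,z^-,0)^\top+\text{products}.
\end{equation}
So \eqref{Pc} and \eqref{prod} give
\begin{equation}\label{Blow}
|\B-\M h|_{s-1}+T^{-1}|\B-\M h|_s\ls\delta\ee+\e.
\end{equation}

For functions of size $O(\ee T)$ in $L^2(\R^2)$, write $u\equiv v$ if $|\eta_1\chi_1(u-v)|_1\ls\ee$. Traces are understood to be multiplied by $\eta$. This relation is preserved under multiplication by smooth functions of $V$, because the commutators lie in $T^{-1}\Psi^{-1}$.

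\begin{lemma}\label{para}
There is a symbol $\M(V,\zeta')$ on $\mathcal C$, equal to $\ii k$ times a smooth real matrix function of $V$ and $\lambda=-\omega/k$, such that $\M(0,\cdot)=\M$ and
\[
\p_x^s\B\equiv\Op(\M(V,\zeta'))\,\p_x^sh.
\]
\end{lemma}
\begin{proof}
On the upper side let $w=\sum_l\binom sl\psi_x^l\,\p_x^{s-l}\p_y^l\phi$. The chain rule and \eqref{prod} give, on $\Gamma$,
\[
\p_x^s\theta=w+N\p_x^s\psi+O(\kappa\ee)\ \text{ in }H^2,\qquad \p_x^sN=\p_yw+O(\kappa\ee)\ \text{ in }H^1.
\]
Indeed, the omitted terms are products whose factors have order at most $s-1$ and $s$ respectively. By Lemma \ref{layer}, $\p_yw\equiv\Op(\ell_-)w$. Hence
\[
\p_x^sN\equiv\Op(\ell_-)\p_x^s\theta-\Op(N\ell_-)\p_x^s\psi.
\]
The lower side is the same up to signs. Insert these relations into
\[
\p_x^s\mathbb B(V)=\mathbb B'(V)\p_x^sV+O(\kappa\ee)\quad\text{in }H^1.\qedhere
\]
\end{proof}

Write $E^{-1}\M(V,\zeta')(\mathbf r_1,\mathbf r_2,\mathbf r_3)=\ii k\,\mathcal N(V,\lambda)$. The matrix $\mathcal N$ is real, and $\mathcal N(0,\lambda)=\operatorname{diag}(\lambda_j-\lambda)$. By the implicit function theorem, $\det\mathcal N$ has a real root $\lambda_j(V)$ near $\lambda_j$, with a real left null vector $l_j(V)$. Both are smooth in $V$, and $l_j(0)$ is the $j$th coordinate vector. For $\lambda$ near $\lambda_j$,
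\begin{equation}\label{left}
l_j(V)\mathcal N(V,\lambda)=(\lambda_j(V)-\lambda)\big(l_j(0)+\rho_j(V,\lambda)\big),\qquad \rho_j(0,\cdot)=0.
\end{equation}

\subsection{The fixed point}
Let $J=\p_t+\langle D_x\rangle$. It is an isomorphism from $H^r$ to $H^{r-1}$, and $J^{\pm1}$ are causal. Put
\[
\tilde X_j=\p_t+\lambda_j(V)\p_x,\qquad H_j=J^{s+1}h_j.
\]
Let $D_j$ solve the transport equation
\begin{equation}\label{Dj}
\tilde X_jD_j=l_j(V)E^{-1}J^{s+1}\B[h],\qquad D_j=0\ \text{ for }t<0.
\end{equation}
Let $\eta_\sigma$ be a fixed cutoff in the variable $t/(\sigma T)$, equal to $1$ for $t\le\sigma T$ and to $0$ for $t\ge2\sigma T$. We define a map $h\mapsto h^\sharp$ by
\[
W_j=H_j-D_j,\qquad h_j^\sharp=\eta_\sigma J^{-s-1}W_j.
\]

\begin{lemma}\label{self}
For suitable $M_0,\delta,\sigma$ and small $\kappa$, this map sends $\mathcal K$ into itself.
\end{lemma}
\begin{proof}
By causality, $h^\sharp=h^a$ for $t<0$. We have $\tilde X_jW_j=R_j$, where
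\[
R_j=\tilde X_jH_j-l_j(V)E^{-1}J^{s+1}\B.
\]
Both $W_j$ and $R_j$ vanish for $t<-1$. By Lemma \ref{lop}, $E^{-1}J^{s+1}\M h$ has components $X_jH_j$. Since $V=O(\kappa/T)$ in $W^{2,\infty}$, \eqref{Blow} gives
\begin{equation}\label{Rj}
|R_j|_{-2}+T^{-1}|R_j|_{-1}\ls\delta\ee+\e.
\end{equation}

Let $\chi^j$ be a cutoff around the $j$th line, supported where $\chi_1=1$. Near its support, $E^{-1}J^{s+1}\p_x^{-s}$ has a symbol in $S^1$. Lemma \ref{para} and \eqref{left} therefore give
\[
\chi^jR_j=-\tilde X_j\Op(\chi^j\rho_j)H+O(\ee)\quad\text{in }L^2(\{|t|<T/10\}).
\]
All commutators here are operators in $T^{-1}\Psi^0$ applied to functions of size $O(\ee T)$ in $L^2$.

On the support of $1-\chi^j$ the operator $\tilde X_j$ is elliptic at high frequency. There it has a parametrix in $\Psi^{-1}$, with error in $T^{-1}\Psi^{-1}$. The low-frequency part of $R_j$ is $O(\ee)$ in $L^2$ by \eqref{Rj}. Thus, for $|t|<T/10$,
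\[
R_j=\tilde X_jS_j+R_j',\qquad |S_j|_0\ls(\delta\ee+\e)T,\qquad |R_j'|_0\ls\ee.
\]

Let $\sigma\le1/30$. Let $\eta_-$ be a cutoff that vanishes for $t\le-2\sigma T$ and equals $1$ for $t\ge-\sigma T$. Since $R_j=\eta_-R_j$,
\[
\tilde X_j(W_j-\eta_-S_j)=\eta_-R_j'-(\p_t\eta_-)S_j.
\]
The $L^2$ estimate for this transport equation, on an interval of length $5\sigma T$, gives
\begin{equation}\label{Wj}
|h^\sharp|_{s+1}\ls\|W\|_{L^2(\{t<3\sigma T\})}\ls|S|_0+\sigma T|R'|_0\ls(\delta+M_0^{-1}+\sigma)\,\ee T.
\end{equation}

Next let $w_j=J^{-s-1}W_j$. For $t<3\sigma T$ we have $X_jw_j=F_j$, where
\[
F_j=J^{-s-1}\big(R_j+(\lambda_j-\lambda_j(V))\p_x(\mathbf 1_{t<3\sigma T}W_j)\big).
\]
By \eqref{Rj} and \eqref{Wj}, $|F_j|_{s-1}\ls\delta\ee+\e$. Integrating, the $H^{s-1}$ norm of $w_j$ on $t<2\sigma T$ is $O(\sigma T|F_j|_{s-1})$. This compensates the derivative of $\eta_\sigma$, so
\[
|X_jh_j^\sharp|_{s-1}\ls(\delta+M_0^{-1})\,\ee.
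\]
It remains to choose $\delta$, $\sigma$ and $M_0^{-1}$ small.
\end{proof}

The map is weakly continuous on $\mathcal K$. Indeed, suppose that $h^\nu\rightharpoonup h$. By Proposition \ref{one}, compactness and uniqueness for \eqref{dir}, the functions $V^\nu$ converge to $V$ in $C^3_{\rm loc}$ with uniform bounds, and $\B[h^\nu]\rightharpoonup\B[h]$. Uniqueness for \eqref{Dj} then identifies the weak limit of $(h^\nu)^\sharp$ as $h^\sharp$. By the Schauder--Tychonoff theorem there is a fixed point.

At a fixed point, $D_j=0$ for $t<\sigma T$. The $l_j(V)$ are independent, and $E$ and $J^{-1}$ are causal. Hence $\B[h]=0$ for $t<\sigma T$. We have obtained a solution of \eqref{wave}--\eqref{RH} on $[0,\sigma T]$ with the given data. It satisfies \eqref{hsup}, \eqref{Pa} and \eqref{Pb}. The construction works whenever $\sigma T\ge1$ and $\kappa=M_0\e T^{3/2}$ is small, that is, whenever $1\le\sigma T\le c_0\e^{-2/3}$.

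\subsection{Uniqueness}
We use the linear estimate of \cite{RWWZ} in the form of \cite[Theorem 3.2]{HWY}; compare \cite{CS09}. There the front is straightened by functions $\Phi^\pm$ that solve the eikonal equations $\Phi_t+u_1\Phi_x-u_2=0$, where $\mathbf u=(u_1,u_2)$. The basic state must satisfy these equations and the jump conditions. Its difference from a planar sheet obeying \eqref{super} must be compactly supported, and small in $W^{2,\infty}$ for $(m,n,\mathbf u)$ and in $W^{3,\infty}$ for $\Phi$. The conclusion is that, for sources vanishing in the past, the good unknown of the linearized problem is bounded in $L^2(\{t<t_1\})$ by the $H^1(\{t<t_1\})$ norms of the interior and boundary sources.

The constants do not depend on the size of the support. So the estimate applies to our solution on short time intervals: extend and cut off the perturbations of $m,n,u_1,\Phi$, define $u_2$ by the eikonal equation, and let the cutoff tend to $1$.

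Suppose that another solution agrees with ours up to a time $t_0$. Straighten both, starting from the same $\Phi^\pm$ at $t_0$, and let $D$ be the difference of the unknowns $(m,n,\mathbf u,\Phi)$. Its good unknown solves the linearized problem with sources quadratic in $(D,\p D)$. The eikonal equations then control the difference of the $\Phi^\pm$. On $\{t<t_1\}$ we obtain
\[
\|D\|_{L^2}\ls\|D\|_{H^3}^2\ls\|D\|_{L^2}\|D\|_{H^6}.
\]
The last factor tends to $0$ as $t_1\downarrow t_0$. Hence $D=0$ slightly beyond $t_0$, which proves uniqueness.

In particular, the solutions built for different $T$ coincide. Taking $\sigma T=\max(t,1)$ gives \eqref{bounds} at time $t$. This completes the proof of Theorem \ref{main}.\qed

\section{Sharpness of the Estimates}\label{S6}

We now prove Theorem \ref{sharp}. Fix $j$, a nonzero $\Xi\in C_c^\infty(\R)$, and $\Theta\in C_c^\infty(0,\frac14)$ with $\int\Theta=1$. With $v_j$ as in \eqref{vj}, let
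\[
\phi^{\rm in}=\mathfrak aT^{-2}\,\Theta\big((t+y/v_j)/T\big)\,\Xi(x-\lambda_jt+\beta_jy).
\]
On the upper side take the Cauchy data of $\phi^{\rm in}$, and let all other data vanish. These data are compatible, and $\e\simeq\mathfrak aT^{-3/2}$. We use Section \ref{S5} with $T/\sigma$ in place of $T$, so that $\kappa\simeq\mathfrak a$ and $\ee\simeq\e$. We can take $\psi^a=0$, $\phi^{a-}=0$, and $\phi^{a+}$ supported in $y\ge1$. Then $f^-=0$ and $f^0=0$. Below, $\iota$ denotes a quantity that is $O(\mathfrak a)+o(1)$ as $T\to\infty$.

\subsection{Amplification}
By the choice of $v_j$, we have $\Box\phi^{\rm in}=O(\mathfrak aT^{-4})$, on a set of area $O(T)$ at each time. Let $u$ equal $\phi^{a+}$ for $t<0$ and $\phi^{\rm in}$ for $t>0$. Then $\Box u=f^++O(\e^2+\e/T)$ in $L^1L^2$. By \eqref{Pc} and Lemma \ref{linB},
\[
z^+=(\p_y+\mu_+)\phi^{\rm in}|_{y=0}+O(\iota\e),\qquad z^-=O(\iota\e)\qquad\text{in }L^2(\{t<T\}).
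\]

The Fourier transform of $\phi^{\rm in}|_{y=0}$ concentrates on the line $\omega=-\lambda_jk$ as $T\to\infty$. By dominated convergence we may replace $\mu_+$ and $E^{-1}$ by their values on that line. There the $j$th row of $E^{-1}$ is a nonzero left null vector of $\M$. Its first entry $d_j$ is nonzero: otherwise the first two columns of $\M$ would force the other entries to vanish. So \eqref{Bz} gives
\[
X_jh_j=2\beta_jd_j\,\mathfrak aT^{-2}\Theta(t/T)\Xi'(x-\lambda_jt)+O(\iota\e)\quad\text{in }L^2(\{t<T\}).
\]
Hence, for $T/2\le t\le T$,
\[
h_j(t)=2\beta_jd_j\,\mathfrak aT^{-1}\Xi'(x-\lambda_jt)+O(\iota\mathfrak a/T)\quad\text{in }L^2_x.
\]

By \eqref{tr1} and \eqref{zeta}, $a_j|_\Gamma=r\,\p_xh_j+O(\e)$ in $L^2_{t,x}$, where $r\ne0$ is the first entry of $\mathbf r_j$. This error is $O(\e T^{-1/2})$ in $L^2_x$ for all $t$ in a set $\mathcal I\subset[T/2,T]$ of measure at least $T/4$. Also $[Y_ja_j^\flat]_0\ls\e$, so
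\[
\|a_j^\flat(t,\cdot+\beta_jy,y)-a_j^\flat(t,\cdot,0)\|_{L^2_x}\ls\e y^{1/2}.
\]
Therefore, if $\mathfrak a_0$, $T_0^{-1}$ and $c_2>0$ are small,
\begin{equation}\label{lower}
\Big|\int a_j(t,x,y)\,\Xi''(\xi_j)\,dx\Big|\ge c_2\,\mathfrak a/T\qquad(t\in\mathcal I,\ \ 1\le y\le c_2T).
\end{equation}
The Cauchy--Schwarz inequality gives the first bound in (i), and an integration by parts gives the second.

\subsection{Steepening}
Let $\mathfrak a=\mathfrak a_0$. Suppose that, for a sequence $T\to\infty$, the solution satisfies \eqref{bounds} on $[0,C_*T]$ with a fixed constant $C_1$. In the variables $\tilde t=t/T$, $\tilde y=y/T$ and $\xi=\xi_j$, put $U_T=Ta_j$.

By \eqref{bounds}, $U_T$ and $\p_\xi U_T$ are bounded. The derivatives $\p_{\tilde t}U_T=T^2X_ja_j$ and $\p_{\tilde y}U_T=T^2Y_ja_j$ are bounded in $L^2_{\rm loc}$. So a subsequence converges in $L^2_{\rm loc}(\{\tilde y>0\})$ to a function $U$ that is Lipschitz in $\xi$.

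The other two waves do not contribute to the limit. Let $l\ne j$ and let $w$ be $a_l$ or $\p_la_l$. The lines of $Y_l$ cross the strip $|\xi_j|\le R$ transversally. Integrating along them gives, at each time,
\[
\iint_{|\xi_j|\le R,\ y\ge1}|w|^2\,dx\,dy\ls R\,\|w\|_{L^2}\|Y_lw\|_{L^2}=O(RT^{-2}).
\]
Thus $Tw\to0$ in $L^2_{\rm loc}$ in the new variables. The same holds when $w$ is a mixed second derivative.

Multiply \eqref{wave} by $T^2$, and let $i,l$ be the indices other than $j$. The term $T^2\p_i\p_l\phi=(T\p_i)(Ta_l)$ tends to $0$ in distributions, since $T\p_i$ is a fixed combination of $\p_{\tilde t}$ and $\p_{\tilde y}$. The only nonlinear term that survives is $q_{jj}U\p_\xi U$. With $w_0=\bar v-\lambda_j$, direct computation gives
\[
2T(\bar g^{ij}\p_i+\bar g^{lj}\p_l)=-\frac{2w_0}{c^2}(\p_{\tilde t}+v_j\p_{\tilde y}),\qquad q_{jj}=-\frac{(\gamma+1)w_0^3}{c^4}.
\]
Consequently
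\[
(\p_{\tilde t}+v_j\p_{\tilde y})U+\nu\,U\p_\xi U=0,\qquad \nu=\frac{(\gamma+1)w_0^2}{2c^2}>0,
\]
for $0<\tilde t<C_*$ and $\tilde y>0$.

Along almost every ray, $U$ is a Lipschitz solution of the Burgers equation until $\tilde t=C_*$, so its characteristics do not cross. Hence, for $\tilde t\le1$,
\[
\p_\xi U\ge-\rho,\qquad \rho=\frac1{\nu(C_*-1)}.
\]
This one-sided bound implies $\|U\|_{L^\infty_\xi}^3\le3\rho\|U\|_{L^2_\xi}^2$.

By uniqueness, the solution for $\tilde t\le1$ is that of Theorem \ref{main}. So \eqref{Pb} bounds $\|U\|_{L^2_\xi}$ there, independently of $C_1$ and $C_*$. It follows that $|U|\ls(C_*-1)^{-1/3}$ for $\tilde t\le1$. On the other hand, \eqref{lower} passes to the limit and gives
\[
\int_{1/2}^1\!\int_0^{c_2}\Big|\int U\,\Xi''\,d\xi\Big|\,d\tilde y\,d\tilde t\ge\tfrac14c_2^2\,\mathfrak a_0.
\]
For large $C_*$ this is a contradiction, which proves (ii).\qed

\appendix
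\section{Some Linear Estimates}\label{SA}

A linear change of $(t,x)$ reduces both lemmas to the case $c=1$, $\bar v=0$. By approximation we may assume that all functions are smooth.

\begin{proof}[Proof of Lemma \ref{linA}]
Rescale all variables by $T$. The time interval is then bounded, and the perturbation of $\Box$ has size $\kappa'$ in the stated norms. Use the multiplier $\p_t+\alpha\p_y+\beta\p_x$, with $\alpha>0$ and $\alpha^2+\beta^2<1$. Its energy density is positive definite, and the energy leaves through $y=0$ with flux
\[
\mathcal F=\tfrac\alpha2(u_y^2+u_t^2-u_x^2)+u_y(u_t+\beta u_x)+O(\kappa')|\p u|^2.
\]
Since $\mathcal F\ge\frac\alpha4u_y^2-C|\p'u|^2$, this proves \eqref{A1}.

The solution with source $Lu$ and zero boundary value satisfies \eqref{A2} by \eqref{A1}. So we may assume that $Lu=0$. Extend the coefficients beyond $t^*$, reflect the boundary value evenly at $t^*$, and solve for all times. By causality it suffices to prove \eqref{A2} on $\R$, with the weight $e^{-t}$ in all norms. With this weight, $\Rea\tau=1$ and $\|\p u\|_{L^2}+|\p u|_0\ls|\p'u|_0$.

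Normalize the coefficient of $\p_y^2$ to $1$. Take a finite partition $\sum\chi_n^2=1$ into smooth symbols with small conic supports, homogeneous of degree $0$ in $(\tau,k)$. Put $u_n=\chi_nu$. By the commutator estimate for Lipschitz coefficients \cite{CM},
\[
\|Lu_n\|_{L^2}\le C_n\kappa'|\p'u|_0.
\]
There are two kinds of patches.

Suppose first that $\Rea\mu\gtrsim|\tau|+|k|$ on the patch. Let $w_\pm=(\p_y\pm\mu)u_n$, so that $(\p_y\mp\mu)w_\pm=\Box u_n$. Let $\|\cdot\|$ be the norm of $L^2_yH^{1/2}$. Pairing with $w_\pm$ and integrating in $y$ gives
\[
|w_+|_0^2+c_n\|w_+\|^2\le\mathcal E,\qquad c_n\|w_-\|^2\le|w_-|_0^2+\mathcal E,
\]
where $\mathcal E=C_n\kappa'(\|w_+\|^2+\|w_-\|^2+|\p'u|_0^2)$. Hence $|w_+|_0^2\le C_n\kappa'|\p'u|_0^2$ for small $\kappa'$.

Otherwise the patch is centered at a point where $\Rea\mu=0$. At such a point $\tau=\ii\omega$, $k=\ell\omega$ with $|\ell|\le1$, and $\mu=\tau\sqrt{1-\ell^2}$. The infimum of $\vartheta=(1+\ell\beta)/\alpha$ over the admissible $(\alpha,\beta)$ is $\sqrt{1-\ell^2}$. Choose $\vartheta$ within $\delta^2$ of it. At the center, the unperturbed flux is the Hermitian form
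\[
\tfrac\alpha2\big(|\hat u_y+\vartheta\tau\hat u|^2-(\vartheta^2-1+\ell^2)|\tau\hat u|^2\big).
\]
The weighted energy identity bounds the integrated flux of $u_n$ from above by $C_n\kappa'|\p'u|_0^2$. On a small enough patch, therefore,
\[
|(\p_y+\mu)u_n|_0^2\le C\delta^2|\p u_n|_0^2+C_n\kappa'|\p'u|_0^2.
\]
Summing over $n$ and taking $\kappa'$ small proves \eqref{A2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{linB}]
The identity follows from $\Box=(\p_y-\mu)(\p_y+\mu)$. The first bound in \eqref{B1} is \eqref{A1} with zero boundary value. The second follows from $|e^{-\mu y}|\le1$. Integration by parts gives $I[\p_iH]=\zeta_i^{\rm in}I[H]-(\p_iy)H|_{y=0}$. Hence
\[
I[\p_iH]=\frac{\zeta_i^{\rm in}}{\zeta_l^{\rm in}}\big(I[\p_lH]+(\p_ly)H|_{y=0}\big)-(\p_iy)H|_{y=0}.
\]
The quotient is bounded and causal by \eqref{zeta}, which gives the third bound.

For \eqref{B2}, let $\Box w=0$, $w|_{y=0}=0$ and $(w,w_t)|_{t=t_0}=(0,w_1)$. Odd reflection and Plancherel's theorem give
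\[
[\p w]_0+\sup_y\|w_y(\cdot,y)\|_{L^2_{t,x}}\ls\|w_1\|_{L^2}.
\]
Hence also $\|w\|_{L^2(\{y\le1\})}\ls\|w_1\|_{L^2}$. Green's formula on $t<t_0$ gives
\[
\Big|\int u(t_0)w_1\Big|\le\Big|\int F_{\rm loc}w\Big|+\Big|\int H^i\p_iw\Big|+\Big|\int_{y=0}u\,w_y\Big|,
\]
and \eqref{B2} follows by duality.
\end{proof}

\end{document}
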